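# Planted 3-SAT with a Monotone Adversary Below the Refutation Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random 3-CNF formula with a planted assignment is solved by a majority vote once it has $O(n\log n)$ clauses. We study the semirandom version, in which an adversary may add any number of further clauses that the planted assignment satisfies. Known tools withstand this adversary when the random part has about $n^{3/2}$ clauses, the threshold for efficiently refuting random formulas.

We show that far fewer clauses suffice. If the adversary knows the planted assignment but not the random clauses, then $n^{5/4+\varepsilon}$ random clauses allow exact recovery in polynomial time. The exponent $5/4$ is optimal for low-degree tests: with $n^{5/4-\varepsilon}$ random clauses, such an adversary can make the formula indistinguishable from an unsatisfiable random one by polynomials of degree $o(n^{2\varepsilon})$. If the adversary also sees the random clauses, we recover the assignment from $n^{4/3}\log^3 n$ of them.

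## 1 Introduction

Planted 3-SAT is a basic average-case model of a satisfiable formula. One fixes an assignment $x$ to $n$ variables and draws $m$ random clauses among those that $x$ satisfies. True literals occur more often than false ones, so a majority vote finds $x$ when $m$ is a large multiple of $n\log n$. A spectral method finds a satisfying assignment already when $m$ is a large multiple of $n$ [Fla03].

These algorithms depend on exact statistics of the distribution. An additional clause satisfied by $x$ is correct information about $x$, and yet such clauses can erase those statistics. This leads to the following question.

> *How many random clauses are needed to find the planted assignment efficiently, if arbitrary satisfied clauses may be added?*

This is the monotone adversary model of [BS95, FK01], applied to satisfiability. We consider two versions.

- An **oblivious** adversary knows $x$ and chooses its clauses independently of the random ones.
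- An **adaptive** adversary also sees the random clauses.

Neither adversary is limited in running time or in the number of clauses it adds.

Two answers look plausible. One is that a nearly linear number of clauses still suffices. The other is $n^{3/2}$, since well below that density the sum-of-squares relaxation of the random clauses has feasible points that say nothing about $x$ [Sch08]. We show that the answer lies strictly between the two, with the lower bound proved for low-degree tests.

**Main contributions.**

- *The threshold for oblivious adversaries.* We give a polynomial-time algorithm for $m\ge n^{5/4+\varepsilon}$ and a matching low-degree lower bound for $m=n^{5/4-\varepsilon}$.
- *An algorithm for adaptive adversaries.* We give a deterministic polynomial-time algorithm for $m\ge n^{4/3}\log^3 n$. The lower bound applies here as well, but we do not close the gap between $5/4$ and $4/3$.

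To our knowledge, no earlier algorithm handles either adversary with $n^{3/2-\Omega(1)}$ random clauses.

**Related work.** Semirandom models are surveyed in [Fei21]. Feige and Vilenchik [FV04] solved planted 3-SAT against an adversary restricted to clauses with three true literals. Marcussen, Mossel and Sandon [MMS26] allow arbitrary satisfied clauses in a different planted model, whose clauses have no negations. For unrestricted additions in our model, one can use the certificates of [AOW15, BM16], which constrain every sum-of-squares solution of the random part. These need about $n^{3/2}$ clauses. The same density appears in other semirandom models, where either the hypergraph [GHKM23] or the literal signs [AMX26] are adversarial.

Hiding an assignment by reweighting the satisfied clause types goes back to [BHL+02], and [FPV18] gives statistical query bounds for fixed weights. Our lower bound uses weights that vary with $n$, in the low-degree framework [Hop18, KWB22]. That a monotone adversary can move a threshold was shown for community detection in [MPW16].

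The closest work in technique is that of Feige, Kim and Ofek [FKO06]. They combine a quadratic count of the clauses with two true literals, which underlies the 3XOR principle of [Fei02], with short parity dependencies. This gives unsatisfiability witnesses at $n^{7/5}$ clauses, which are not known to be efficiently findable. We use the same two ingredients for search.

We also use the clause inequality of the Karloff–Zwick relaxation [KZ97], graphs on pairs of variables as in [NV08, GKM22], and ball growing [Awe85]. The analysis uses Grothendieck's inequality as in [GV16] and stability of regularized minimizers [BE02]. Reweighting a semirandom input appears in [CG18] for matrix completion.

**Notation.** We write $\log$ for the base-two logarithm, $t_+=\max(t,0)$ and $t_-=\max(-t,0)$. We set $N=\binom n3$ and $x_T=\prod_{i\in T}x_i$. For matrices, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_F$ are the Frobenius inner product and norm, and $\|\cdot\|_{\max}$ is the largest absolute entry. "With high probability" means with probability $1-o(1)$, and $n$ is always large enough.

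Section 2 defines the model and Section 3 states the results. Sections 4 and 5 prove the lower and upper bounds, and Section 6 lists open problems.

## 2 Problem Setup and Preliminaries

A clause $C$ consists of a triple $T(C)\subseteq[n]$ and signs $c_i\in\{\pm1\}$ for $i\in T(C)$. Under $x\in\{\pm1\}^n$ its literals have values $\ell_i=c_ix_i$, and it is satisfied if some $\ell_i$ equals $1$. Let $\mathcal U$ be the set of all $8N$ clauses, and let $\mathcal U_x$ be the $7N$ clauses satisfied by $x$.

Fix $x$. The random part $\mathcal R$ contains each clause of $\mathcal U_x$ independently with probability $p=m/(7N)$. The algorithm receives the unordered set
$$\mathcal C=\mathcal R\cup\mathcal A,\qquad \mathcal A\subseteq\mathcal U_x .$$
The adversary is oblivious if the possibly random set $\mathcal A$ is independent of $\mathcal R$. It is adaptive if $\mathcal A$ is unrestricted.

**Parity.** A satisfied clause is *odd* if it has one or three true literals, and *even* if it has two. Let $\mathcal O$ and $\mathcal E$ be these two sets, so that $|\mathcal O|=4N$ and $|\mathcal E|=3N$. With $\sigma(C)=\prod_i c_i$, a satisfied clause is odd exactly when $x_{T(C)}=\sigma(C)$.

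**The relaxation.** Let $\mathcal X$ be the set of positive semidefinite matrices indexed by $\{0,\dots,n\}$ with unit diagonal. It contains $X^\star=(1,x)(1,x)^\top$. Define
$$q_C(X)=\langle Q_C,X\rangle=\sum_{i\in T(C)}c_iX_{0i}-\sum_{\{i,j\}\subseteq T(C)}c_ic_jX_{ij},$$
where $Q_C$ is symmetric. Then $\|Q_C\|_F^2=3$ and $|q_C(X)|\le 6\|X\|_{\max}$. Also,
$$q_C(X^\star)=0\ \text{ for }C\in\mathcal O,\qquad q_C(X^\star)=2\ \text{ for }C\in\mathcal E. \tag{1}$$
For a set $\mathcal S$ of clauses, put
$$\mathcal K(\mathcal S)=\{X\in\mathcal X:\ q_C(X)\ge0\text{ for all }C\in\mathcal S\}.$$
If $\mathcal S\subseteq\mathcal U_x$, this set contains both $I$ and $X^\star$. Adding clauses only shrinks it.

In the analysis we write $a_i=x_iX_{0i}$ and $b_{jl}=x_jx_lX_{jl}$. For $i\in T(C)$, let $j,l$ denote the other two variables. Since $\ell_j\ell_l$ equals $\ell_i$ on odd clauses and $-\ell_i$ on even clauses,
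$$q_C(X)=\sum_{i\in T(C)}\ell_i(a_i-b_{jl})\ \ (C\in\mathcal O),\qquad q_C(X)=\sum_{i\in T(C)}\ell_i(a_i+b_{jl})\ \ (C\in\mathcal E). \tag{2}$$

We will use the following two published results.

**Fact 1** ([NV08]). *There is an absolute constant $c$ such that, for every fixed $k>3$ and large $n$, any family of more than $n^{3/2+c/k}$ distinct triples in $[n]$ has a nonempty subfamily of at most $k$ triples whose symmetric difference is empty.*

**Fact 2** ([JL84]). *A random linear map into dimension $O(\eta^{-2}\log n)$ preserves all inner products among $n+1$ given unit vectors up to an additive error $\eta$, with probability at least $1/2$.*

We treat convex programs as solved exactly. The arguments have inverse-polynomial slack, so inverse-polynomial accuracy is enough.

## 3 Main Results

We first describe an adversary that hides the assignment, and then give the algorithms.

### 3.1 Computational limits

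Fix $0<\varepsilon<1/4$. Let $m=n^{5/4-\varepsilon}$, $\beta=n^{-1/4}$ and $\bar p=p/\beta$. For a clause with literal values $\ell_1,\ell_2,\ell_3$ under $x$, define
$$f_C(x)=-\tfrac\beta4(\ell_1\ell_2+\ell_1\ell_3+\ell_2\ell_3)+\big(1-\tfrac{3\beta}4\big)\ell_1\ell_2\ell_3 .$$
For $0,1,2,3$ true literals, $1+f_C(x)$ equals $0$, $2-\beta/2$, $\beta$, $2-3\beta/2$, respectively.

Let $\mathbb P$ be the law of the formula obtained by choosing $x$ uniformly and including each clause independently with probability $\bar p(1+f_C(x))$. This probability is $0$ for unsatisfied clauses, $p$ for even clauses, and more than $p$ for odd clauses. So $\mathbb P$ is produced by an oblivious adversary that adds random odd clauses. Let $\mathbb Q$ include every clause of $\mathcal U$ independently with probability $\bar p$.

**Theorem 1.** *A formula drawn from $\mathbb Q$ is unsatisfiable with high probability. If $D=o(n^{2\varepsilon})$, then uniformly over all polynomials $g$ of degree at most $D$ in the clause indicators,*
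$$|\mathbb E_{\mathbb P}\,g-\mathbb E_{\mathbb Q}\,g|\le o(1)\sqrt{\operatorname{Var}_{\mathbb Q}g}.$$

An algorithm that finds a satisfying assignment under $\mathbb P$ distinguishes $\mathbb P$ from $\mathbb Q$ with vanishing error. Theorem 1 shows that low-degree tests cannot do so. It is unconditional for this class of tests. For general algorithms it is only evidence, since low-degree predictions can fail [BHJK25].

### 3.2 Efficient and robust recovery

Our main result matches the exponent in Theorem 1.

**Theorem 2.** *For every fixed $0<\varepsilon\le1/10$ there is a randomized algorithm with running time $n^{O(1/\varepsilon)}$ and the following property. If $m\ge n^{5/4+\varepsilon}$, then for every $x$ and every oblivious adversary it returns $x$ with high probability.*

A slightly larger random part defeats all adversaries simultaneously.

**Theorem 3.** *There is a deterministic polynomial-time algorithm with the following property. If $m\ge n^{4/3}\log^3n$, then for every $x$, with high probability over $\mathcal R$, it returns $x$ on every formula $\mathcal C$ with $\mathcal R\subseteq\mathcal C\subseteq\mathcal U_x$.*

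Both algorithms rest on the same idea. By (1), the even clauses give a quadratic signal that no added clause can cancel. The adversary can only dilute this signal with odd clauses. Each odd clause is a correct parity equation, however, and beyond about $n^{3/2}$ such equations the rest follow from short dependencies. So we can find a set of about $n^{3/2}$ clauses in which the signal has strength about $m/n^{3/2}$.

This strength must exceed the amount by which a matrix can overfit $\mathcal R$. In general that amount is about $\sqrt{n/m}$, which gives the exponent $4/3$. Against an oblivious adversary, a stable estimator overfits by only about $n/m$, which gives $5/4$.

**Example 1** (Redundant clauses). Split the variables into blocks of size $n^{1/2}$ and add every odd clause inside each block. The adversary has added $\Theta(n^2)$ clauses, far more than $n^{3/2}$. Their parity equations still leave $\sqrt n$ separate systems, one per block, so the number of added clauses says little about what they contribute. Our algorithms measure this through parity dependencies.

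The results can be summarized as follows.

1. Below $n^{5/4}$, both adversaries defeat low-degree tests.
2. Above $n^{5/4}$, recovery is efficient against oblivious adversaries.
3. Above $n^{4/3}$, recovery is efficient against adaptive adversaries.

## 4 Proof of Lower Bound

Each assignment falsifies $N$ clauses, and $\bar pN=\Theta(n^{3/2-\varepsilon})$. Hence a formula from $\mathbb Q$ is satisfiable with probability at most $2^n(1-\bar p)^N=o(1)$.

Let $\chi_C=(\mathbf 1_{C\in\mathcal C}-\bar p)/\sqrt{\bar p(1-\bar p)}$ and $\kappa=\bar p/(1-\bar p)$. The products $\chi_S=\prod_{C\in S}\chi_C$ form an orthonormal basis under $\mathbb Q$. By Cauchy–Schwarz, it suffices to show that
$$\Sigma:=\sum_{1\le|S|\le D}(\mathbb E_{\mathbb P}\chi_S)^2=o(1).$$

Given $x$, the variables $\chi_C$ are independent with means $\sqrt\kappa f_C(x)$. Let $x'$ be an independent copy of $x$. For any sequence of clauses $C_1,\dots,C_k$, with repetitions allowed, $\mathbb E\prod_r f_{C_r}(x)f_{C_r}(x')$ is a square and so is nonnegative. Therefore
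$$\Sigma\le\sum_{k=1}^D\frac{\mathbb EW^k}{k!},\qquad W=\kappa\sum_{C\in\mathcal U}f_C(x)f_C(x').$$

Put $z_i=x_ix_i'$. Summing over the eight sign patterns on each triple gives
$$W=8\kappa\Big[\tfrac{\beta^2}{16}(n-2)\sum_{i<j}z_iz_j+\big(1-\tfrac{3\beta}4\big)^2\sum_{i<j<l}z_iz_jz_l\Big].$$
By hypercontractivity [O'D14, Theorem 9.21], a polynomial $h$ of degree $r$ in uniform signs satisfies $\|h\|_k\le k^{r/2}\|h\|_2$. The two sums therefore have $L^k$ norms at most $kn$ and $k^{3/2}n^{3/2}$.

Since $\kappa=O(n^{-3/2-\varepsilon})$ and $\beta^2=n^{-1/2}$, we get $\|W\|_k\le Kn^{-\varepsilon}k^{3/2}$ for an absolute constant $K$. Using $k!\ge(k/e)^k$,
$$\Sigma\le\sum_{k=1}^D\big(eKn^{-\varepsilon}\sqrt D\big)^k=o(1).\qquad\square$$

## 5 Proofs of Upper Bounds

We may assume that $m$ equals the bound in the relevant theorem. Indeed, a denser random part is the union of one with this density and an independent set of clauses, which we assign to the adversary.

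### 5.1 From a weak estimate to exact recovery

In this subsection $n^{1.2}\le m\le n^{1.4}$. Put
$$\delta=\sqrt{n/m}\,\log n,\qquad t(X)=\frac1n\sum_{i=1}^na_i.$$
Call $y\in[-1,1]^n$ *informative* if $\langle x,y\rangle\ge14\delta n$. In particular, the first row $(X_{0i})_{i\in[n]}$ is informative when $t(X)\ge14\delta$.

**Proposition 1.** *There is a polynomial-time procedure* Complete *such that the following hold with high probability over $\mathcal R$.*

*(a) The only assignment satisfying $\mathcal R$ is $x$.*

*(b) Every $X\in\mathcal K(\mathcal R)$, with $t=t(X)$, satisfies*
$$\frac1n\sum_i|a_i-t|\le7\delta,\qquad \frac1{|\mathcal E|}\sum_{C\in\mathcal E}|q_C(X)-2t|\le54\delta,\qquad \sum_{C\in\mathcal R\cap\mathcal E}q_C(X)\le(t_++25\delta)m .$$

*(c)* Complete$(\mathcal C,y)$ *returns $x$ whenever $\mathcal R\subseteq\mathcal C\subseteq\mathcal U_x$ and $y$ is informative.*

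It is therefore enough to produce a polynomial-size list containing an informative vector. We run Complete on each member and return an assignment that satisfies $\mathcal C$. The proposition relies on two lemmas, proved in the appendices.

**Lemma 1.** *Let $\mathcal F\subseteq\mathcal U_x$, and let $\varphi$ be $1$-Lipschitz with $\varphi(0)=0$. With high probability,*
$$\sup_{X\in\mathcal X}\Big|\sum_{C\in\mathcal F}(\mathbf 1_{C\in\mathcal R}-p)\,\varphi(q_C(X))\Big|\le\delta m .$$

**Lemma 2.** *With high probability, $x$ is the only assignment satisfying $\mathcal R$. Moreover, a polynomial-time procedure recovers $x$ from any $\mathcal C$ with $\mathcal R\subseteq\mathcal C\subseteq\mathcal U_x$ together with any assignment that has at most $n/100$ errors.*

*Proof of Proposition 1.* Part (a) is in Lemma 2.

For (b), apply Lemma 1 with $\mathcal F=\mathcal O$ and $\varphi(u)=u_-$. Since $q_C(X)\ge0$ on $\mathcal R$, we obtain $\sum_{C\in\mathcal O}q_C(X)_-\le7\delta N$.

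Fix a triple $\{i,j,l\}$ and sum over its four odd clauses. By (2), $\sum q_C=0$ and $\sum\ell_iq_C=4(a_i-b_{jl})$. Hence
$$|a_i-b_{jl}|\le\tfrac14\sum|q_C|=\tfrac12\sum(q_C)_-.$$
So the average of $|a_i-b_{jl}|$ over distinct $i,j,l$ is at most $3.5\delta$.

Comparing $a_i$ and $a_{i'}$ through the same $b_{jl}$ shows that the average of $|a_i-a_{i'}|$ is at most $7\delta$. This gives the first inequality.

On an even clause $\sum_i\ell_i=1$, so (2) gives
$$|q_C-2t|\le\sum_{i\in T(C)}\big(2|a_i-t|+|a_i-b_{jl}|\big).$$
Averaging gives the second inequality. Lemma 1 with $\mathcal F=\mathcal E$ and $\varphi(u)=u$ then bounds the third sum by $\frac37m(2t+54\delta)+\delta m\le(t_++25\delta)m$.

For (c), Complete maximizes $\sum_iy_iX_{0i}$ over $\mathcal K(\mathcal C)$. Since $X^\star$ is feasible, the maximizer satisfies
$$\langle x,y\rangle\le\sum_iy_ix_ia_i\le t\langle x,y\rangle+7\delta n .$$
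Thus $t\ge1/2$. By (b), at most $14\delta n$ indices have $a_i\le0$. So the signs of the $X_{0i}$ have at most $n/100$ errors, and Complete applies Lemma 2 to them. $\square$

Both algorithms also use the usual perceptron argument. Let $\Pi_{\mathcal K}$ denote Frobenius projection onto $\mathcal K$.

**Lemma 3.** *Let $\mathcal K$ be closed and convex with $X^\star\in\mathcal K$, and let $b,\gamma>0$. Set $X_0=I$ and $X_{k+1}=\Pi_{\mathcal K}(X_k+\gamma b^{-2}B_k)$. If $\|B_k\|_F\le b$ and $\langle B_k,X^\star-X_k\rangle\ge\gamma$ for all $k<K$, then $K\le(n+1)^2b^2/\gamma^2$.*

*Proof.* Projection does not increase the distance to $X^\star$. So each step lowers $\|X_k-X^\star\|_F^2$ by at least $2\gamma^2/b^2-\gamma^2/b^2$. The initial value is at most $(n+1)^2$. $\square$

### 5.2 Proof of Theorem 2

Condition on $\mathcal A$. Split $\mathcal C$ into $\mathcal C_1$ and $\mathcal C_2$ by independent fair coins. We apply Proposition 1 to $\mathcal R\cap\mathcal C_1$, which is a random part with parameter $m/2$. The corresponding $\delta$ tends to zero.

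Let $M=\lceil n^{3/2+\varepsilon/2}\rceil$. By Fact 1, choose $L=O(1/\varepsilon)$ so that any family of more than $M$ distinct triples has a nonempty subfamily of at most $L+1$ triples with empty symmetric difference. Put $\theta=1/(12L)$.

Given $X\in\mathcal X$, we can compute $\widehat X$ with $\|\widehat X-X\|_{\max}\le\theta/6$ in a fixed set $\mathcal N$ of size $\exp(O(L^2n\log^2n))$. To do so, apply Fact 2 to the Gram vectors of $X$ and round the coordinates to multiples of $1/n$, repeating until the error bound holds. Define
$$\mathcal L(\widehat X)=\{C\in\mathcal U:\ q_C(\widehat X)\le2\theta\}.$$
This set contains every clause with $q_C(X)\le\theta$, and all its clauses have $q_C(X)\le3\theta$.

**First stage.** Start from $X_0=I$. For $k=0,\dots,48L^2(n+1)^2$, do the following.

1. Add the first row of $X_k$ to the list, and put $\mathcal L=\mathcal L(\widehat X_k)$.
2. Call a triple $T$ *spanned* if it is the symmetric difference of the triples of a set $\mathcal I(T)\subseteq\mathcal C_1\cap\mathcal L$ of at most $L$ clauses. Find the set $\mathcal T$ of spanned triples by exhaustive search, and fix one $\mathcal I(T)$ for each. Put $\pi(T)=\prod_{C\in\mathcal I(T)}\sigma(C)$, and put $\pi(T)=0$ for $T\notin\mathcal T$.
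3. If $|\mathcal T|\le N/100$, stop and output $\mathcal G=\{C\in\mathcal L:\ T(C)\notin\mathcal T\}$.
4. Otherwise, for each pair $j<l$, add $\pm y^{jl}$ to the list. Here $y^{jl}_i=\pi(\{i,j,l\})$ for $i\ne j,l$, and $y^{jl}_j=y^{jl}_l=0$. Update $X_k$ as in Lemma 3, with $\mathcal K=\mathcal K(\mathcal C_1)$, $\gamma=1/4$, $b=\sqrt3L$ and
$$B_k=\frac1{|\mathcal T|}\sum_{T\in\mathcal T}\sum_{C\in\mathcal I(T)}Q_C .$$

If the loop never stops, put $\mathcal G=\emptyset$.

**Second stage.** Let $\mathcal S=\mathcal C_2\cap\mathcal G$, $\tau=n^{-1/4}$ and $\lambda=144/\tau$. Compute the minimizer $Y=Y(\mathcal S)$, over positive definite matrices in $\mathcal X$, of
$$F_{\mathcal S}(Y)=\sum_{C\in\mathcal S}(\tau-q_C(Y))_+-\lambda\ln\det Y .$$
The minimizer exists and is unique. For each $j\in\{0,\dots,n\}$, add $\pm(\operatorname{sign}Y_{ji})_{i\in[n]}$ to the list.

The analysis has three steps.

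**Lemma 4.** *On the event of Proposition 1, either the first stage lists an informative vector, or $|\mathcal E\setminus\mathcal G|\le(0.01+o(1))|\mathcal E|$.*

**Lemma 5.** *With high probability, $|\mathcal S|\le4M$.*

**Lemma 6.** *With high probability, all but $o(N)$ clauses $C\in\mathcal G\cap\mathcal E$ satisfy $q_C(Y)>\tau/2$.*

We first deduce the theorem from these lemmas.

*Proof of Theorem 2.* Suppose that the first stage lists no informative vector. By Lemmas 4 and 6, $q_C(Y)>0$ for all but a fraction $0.01+o(1)$ of $\mathcal E$. Define $a_i$ and $b_{jl}$ from $Y$.

Consider the two even clauses on $\{i,j,l\}$ in which the literal of $i$ is true. By (2), their values $q_C(Y)$ sum to $2(a_i+b_{jl})$. Each even clause has two true literals. So $a_i+b_{jl}\le0$ for at most a fraction $0.02+o(1)$ of the choices of $(i,\{j,l\})$.

Let $\alpha$ be the fraction of indices with $a_i\le0$, and let $\alpha'$ be the fraction of pairs with $b_{jl}\le0$. Then $\alpha\alpha'\le0.02+o(1)$, so one of the two is at most $0.15$.

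If $\alpha\le0.15$, the signs of row $0$ agree with $x$ in at least $0.85n$ places. If $\alpha'\le0.15$, then for some $j$ the signs of row $j$ agree with $x_jx$ in at least $0.85n$ places. In both cases the list contains an informative vector, and Proposition 1 completes the proof. $\square$

It remains to prove the three lemmas.

*Proof of Lemma 4.* Assume that no informative vector is listed, and consider an iteration that reaches step 4.

Suppose that $\pi(T)\ne x_T$ for fewer than a quarter of the triples in $\mathcal T$. Then
$$\sum_{j<l}x_jx_l\langle x,y^{jl}\rangle=3\sum_{T\in\mathcal T}\pi(T)x_T\ge\frac{3N}{200}=\frac{n-2}{200}\binom n2 .$$
So some $\pm y^{jl}$ is informative, a contradiction.

Hence at least a quarter of the predictions are wrong. If all clauses of $\mathcal I(T)$ are odd, then $\pi(T)=x_T$. So every wrong prediction uses an even clause, and (1) gives $\langle B_k,X^\star\rangle\ge1/2$. On the other hand, $\langle B_k,X_k\rangle\le3\theta L=1/4$. By Lemma 3, step 4 cannot be reached in every iteration, so the loop stops.

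At the stopping time $t(X_k)<14\delta$. Proposition 1(b) shows that the average of $q_C(X_k)_+$ over $\mathcal E$ is at most $82\delta$. Thus $\mathcal L$ misses at most a fraction $82\delta/\theta=o(1)$ of $\mathcal E$. Removing the spanned triples loses at most another $0.01$. $\square$

*Proof of Lemma 5.* Fix $\mathcal C$ and $\widehat X\in\mathcal N$. Scan $\mathcal C\cap\mathcal L(\widehat X)$ in a fixed order, revealing the coins one at a time. Call a clause *new* if its triple is not the symmetric difference of the triples of at most $L$ previously scanned clauses of $\mathcal C_1$. Whether a clause is new is determined before its coin is revealed.

The new clauses placed in $\mathcal C_1$ have distinct triples. No nonempty set of at most $L+1$ of these triples has empty symmetric difference, since the last clause of such a set would not be new. So at most $M$ new clauses are placed in $\mathcal C_1$. The probability of seeing $4M$ new clauses is therefore at most
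$$\Pr[\operatorname{Bin}(4M,1/2)\le M]\le e^{-M/2}.$$
Since $|\mathcal N|e^{-M/2}=o(1)$, with high probability there are fewer than $4M$ new clauses for every $\widehat X\in\mathcal N$. For the matrix at which the first stage stops, every clause of $\mathcal S$ is new. $\square$

*Proof of Lemma 6.* We prove two deterministic statements about the minimizer and then combine them.

*Stability.* Let $Y\in\mathcal X$ be positive definite and let $\Delta$ be symmetric. The vectors $Y^{1/2}e_i$ have unit length, so
$$\|\Delta\|_{\max}\le\|Y^{-1/2}\Delta Y^{-1/2}\|_F .$$
The square of the right side is the second derivative of $-\ln\det$ at $Y$ in direction $\Delta$. Thus $F_{\mathcal S}$ is $\lambda$-strongly convex with respect to $\|\cdot\|_{\max}$.

Now let $\Delta=Y(\mathcal S\cup\{C\})-Y(\mathcal S)$. The two objectives differ by at most one term, which is $6$-Lipschitz. Adding the strong convexity inequalities at the two minimizers gives $\lambda\|\Delta\|_{\max}^2\le6\|\Delta\|_{\max}$. Hence
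$$|q_C(Y(\mathcal S\cup\{C\}))-q_C(Y(\mathcal S))|\le36/\lambda=\tau/4. \tag{3}$$

*Fit to the sample.* Compare $Y$ with $Y'=(1-\tau)Y+\tau X^\star$, and put $h_C=(\tau-q_C(Y))_+$. By (1),
$$\tau-q_C(Y')=(1-\tau)(\tau-q_C(Y))+\tau^2-2\tau\mathbf 1_{C\in\mathcal E}.$$
So the term of an odd clause rises by at most $\tau^2$, and the term of an even clause falls by at least $\min(h_C,\tau)$. Since $Y'\succeq(1-\tau)Y$, the term $-\lambda\ln\det$ rises by at most $2\lambda\tau(n+1)$. Optimality of $Y$ gives
$$\sum_{C\in\mathcal S\cap\mathcal E}\min(h_C,\tau)\le\tau^2|\mathcal S|+2\lambda\tau(n+1).$$
Therefore
$$\#\{C\in\mathcal S\cap\mathcal E:\ q_C(Y)\le3\tau/4\}\le4\tau|\mathcal S|+8\lambda(n+1). \tag{4}$$

*Clauses outside the sample.* Condition on $\mathcal C_1$ and on the randomness of the first stage. This fixes $\mathcal G$. A clause of $\mathcal C_1\cap\mathcal L$ spans its own triple, so $\mathcal G\cap\mathcal C_1=\emptyset$. Because the adversary is oblivious, the clauses of $\mathcal G\cap\mathcal U_x$ now belong to $\mathcal S$ independently, each with probability at least $p/2$.

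For $C\in\mathcal G\cap\mathcal E$, define the event
$$E_C=\{\,q_C(Y(\mathcal S\cup\{C\}))\le3\tau/4\ \text{ and }\ |\mathcal S\cup\{C\}|\le4M+1\,\}.$$
It is independent of the event $C\in\mathcal S$. By (3), it occurs whenever $q_C(Y)\le\tau/2$ and $|\mathcal S|\le4M$. Using (4),
$$\sum_{C\in\mathcal G\cap\mathcal E}\Pr[E_C]\le\frac2p\sum_{C\in\mathcal G\cap\mathcal E}\Pr[E_C,\ C\in\mathcal S]\le\frac2p\big(4\tau(4M+1)+8\lambda(n+1)\big)=O(Nn^{-\varepsilon/2}).$$
Markov's inequality and Lemma 5 finish the proof. $\square$

### 5.3 Proof of Theorem 3

Here $m=n^{4/3}\log^3n$. The independence used in Lemma 6 is no longer available. We replace it with a weighting procedure that is valid for every choice of the adversary.

**Proposition 2.** *There are an absolute constant $c>0$ and a deterministic polynomial-time procedure that maps any nonempty $\mathcal L\subseteq\mathcal U$ to a probability distribution $w$ on $\mathcal L$, with the following property. With high probability over $\mathcal R$, every $\mathcal L\subseteq\mathcal U_x$ with $|\mathcal L\cap\mathcal R\cap\mathcal E|\ge0.3m$ satisfies*
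$$w(\mathcal E)\ge\frac{c\,m}{n^{3/2}\log^2n}.$$

Before proving it, we show that it implies the theorem.

*Proof of Theorem 3.* Put $\tau=400\delta$ and $X_0=I$. For $k=0,\dots,\lceil3(n+1)^2/\tau^2\rceil$, do the following.

1. Add the first row of $X_k$ to the list.
2. Let $\mathcal L_k=\{C\in\mathcal C:\ q_C(X_k)\le\tau\}$, and stop if this set is empty.
3. Apply Proposition 2 to $\mathcal L_k$ and put $B_k=\sum_Cw(C)Q_C$. Update $X_k$ as in Lemma 3, with $\mathcal K=\mathcal K(\mathcal C)$, $\gamma=\tau$ and $b=\sqrt3$.

Suppose that no listed vector is informative, so that $t(X_k)<14\delta$ throughout. By Proposition 1(b), the nonnegative numbers $q_C(X_k)$, for $C\in\mathcal R\cap\mathcal E$, sum to at most $39\delta m$. So fewer than $0.1m$ of them exceed $\tau$. With high probability $|\mathcal R\cap\mathcal E|\ge0.4m$, and then $|\mathcal L_k\cap\mathcal R\cap\mathcal E|\ge0.3m$.

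Proposition 2 now gives
$$w(\mathcal E)\ge c\,n^{-1/6}\log n\ge400\,n^{-1/6}(\log n)^{-1/2}=\tau .$$
Hence $\langle B_k,X^\star\rangle\ge2\tau$, while $\langle B_k,X_k\rangle\le\tau$. This holds in every iteration, which contradicts Lemma 3. So the list contains an informative vector. $\square$

*Proof of Proposition 2.* Let $d=\lceil\sqrt n\rceil$. With high probability, $\mathcal R$ has the following two properties.

- **(R1)** Each variable lies in at most $d$ clauses of $\mathcal R$.
- **(R2)** For all $U,V\subseteq[n]$ with $|V|\le2d$, at most $6(|U|+|V|)\log n$ clauses of $\mathcal R$ contain a variable of $U$ and a different variable of $V$.

Property (R1) follows from the Chernoff bound, since the mean degree is $3m/n=o(d)$. In (R2) we may assume that both sets are nonempty. The mean count is at most $7pn|U||V|=o(|U|)$. The tail probability is therefore at most $n^{-6(|U|+|V|)}$, and a union bound applies. In particular, each pair of variables lies in at most $12\log n$ clauses of $\mathcal R$.

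**A signed graph.** Greedily choose a maximal set $\mathcal P\subseteq\mathcal L$ such that any two of its clauses share at most one variable and each variable lies in at most $d$ of its clauses. Then $|\mathcal P|\le nd/3$.

Build a multigraph on $[n]\times[n]$, with loops allowed. For each $C\in\mathcal L$ and $C'\in\mathcal P$, add the following edges, over all ways of naming the variables.

- If $T(C)=\{l,i,j\}$ and $T(C')=\{l,i',j'\}$, join $(i,j')$ to $(i',j)$.
- If $T(C)=\{u,v,j\}$ and $T(C')=\{u,v,j'\}$, join $(h,j)$ to $(h,j')$ for every $h\in[n]$.

Each such edge has *labels* $C,C'$ and *sign* $\sigma(C)\sigma(C')$.

In the analysis, give vertex $(i,j)$ the value $x_ix_j$. Call an edge *violated* if its sign differs from the product of its endpoint values. That product equals $x_{T(C)}x_{T(C')}$. So an edge is violated precisely when exactly one of its labels is even.

**A cover by shallow trees.** Repeat the following until no vertex remains. Choose a root, and find the least $\rho\ge0$ such that, in the remaining graph, the ball of radius $\rho+1$ is at most twice as large as the ball of radius $\rho$. Record a breadth-first tree of the larger ball, and delete the smaller ball.

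The trees have depth at most $\Lambda=2\log n+1$ and total size at most $2n^2$. Every edge has both endpoints in some tree, namely the one recorded when an endpoint is first deleted.

**The distribution.** Suppose first that some edge has both endpoints in one tree and forms, with their two paths to the root, a closed walk whose signs have product $-1$. This walk contains a violated edge. Output the uniform distribution on its labels, counted with multiplicity. Then $w(\mathcal E)\ge1/(4\Lambda+2)$, which is more than required.

Otherwise, give weight $1$ to each clause of $\mathcal P$. For every tree, every vertex of that tree and every edge on its path to the root, add weight $1/d$ to each label of that edge. Let $w$ be the normalized weights. The total weight is at most
$$nd/3+4\Lambda n^2/d\le5\Lambda n^{3/2}.$$

Let $Z$ be the set of vertices whose path to the root, in at least one tree, contains a violated edge. The even clauses have total weight at least $|\mathcal P\cap\mathcal E|+|Z|/d$.

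Moreover, *$Z$ meets every violated edge*. Indeed, take a tree containing both endpoints. If neither endpoint were in $Z$, the resulting closed walk would have exactly one violated edge, and so its signs would have product $-1$.

It now suffices to prove that
$$|\mathcal P\cap\mathcal E|+|Z|/d\ge\frac{m}{4000\log n}. \tag{5}$$

**Counting violated edges.** We may assume that $|\mathcal P\cap\mathcal E|\le m/(4000\log n)$. Call a variable *saturated* if it lies in $d$ clauses of $\mathcal P$. By maximality, each clause of $\mathcal L\cap\mathcal R\cap\mathcal E$ either shares at least two variables with a clause of $\mathcal P$, possibly itself, or contains a saturated variable.

Discard those that share two variables with an even clause of $\mathcal P$. By (R2), there are at most $36|\mathcal P\cap\mathcal E|\log n$ of them. Also discard those containing a variable that lies in more than $d/2$ even clauses of $\mathcal P$. There are at most $6|\mathcal P\cap\mathcal E|/d$ such variables, so by (R1) this removes at most $6|\mathcal P\cap\mathcal E|$ clauses. At least $0.29m$ clauses remain, and one of the following cases holds.

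*Case 1: at least $0.1m$ remaining clauses $C$ share two variables with an odd $C'\in\mathcal P$.* For each such $C$, fix $C'$ and write $T(C)=\{u,v,j\}$ and $T(C')=\{u,v,j'\}$. For every $h$, the set $Z$ contains $(h,j)$ or $(h,j')$.

A given variable plays the role of $j$ for at most $d$ clauses $C$, by (R1). It plays the role of $j'$ for at most $12d\log n$ clauses $C$, since there are at most $d$ choices of $C'$ and each fixes $\{u,v\}$. Thus $Z$ has at least $0.1m/(13d\log n)$ vertices with first coordinate $h$. Summing over $h$ and using $d^2\le2n$ gives
$$|Z|/d\ge\frac{m}{260\log n}.$$

*Case 2: at least $0.1m$ remaining clauses $C$ contain a saturated variable.* For each such $C$, fix a saturated variable $l$ and write $T(C)=\{l,i,j\}$. At least $d/2$ odd clauses $C'\in\mathcal P$ contain $l$. For each of them write $T(C')=\{l,i',j'\}$. This gives at least $0.05md$ pairs $(C,C')$, and for each pair $Z$ contains $(i,j')$ or $(i',j)$.

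We count the pairs with $(i,j')\in Z$ according to the value $v$ of $j'$. Let $U_v=\{i:(i,v)\in Z\}$. Let $V_v$ be the set of variables other than $v$ that share a clause of $\mathcal P$ with $v$, so that $|V_v|\le2d$. The clause $C$ contains $i\in U_v$ and $l\in V_v$. Also, $C$ and $v$ determine $C'$, because only one clause of $\mathcal P$ contains both $l$ and $v$. By (R2), the number of these pairs is at most
$$\sum_v6(|U_v|+2d)\log n=6(|Z|+2dn)\log n .$$
The same bound holds for the pairs with $(i',j)\in Z$. Hence
$$|Z|/d\ge\frac{m}{240\log n}-2n .$$

In both cases (5) follows. $\square$

## 6 Conclusion and Outlook

Adding satisfied clauses changes the complexity of planted 3-SAT, but it does not push recovery up to the refutation threshold. Against oblivious adversaries, our algorithm and the low-degree bound meet at the exponent $5/4$. Several questions remain.

1. *Adaptive adversaries.* Is $5/4$ also the exponent in the adaptive model? Our analysis of the stable estimator needs the added clauses to be independent of the random ones.
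2. *Reductions.* Can hardness below $n^{5/4}$ be derived from noisy 3-XOR? A reduction would have to produce even clauses without ever producing a falsified one.
3. *Other predicates.* What is the corresponding threshold for $k$-SAT and for general constraint satisfaction problems?
4. *Running time.* Can $n^{\varepsilon}$ in Theorem 2 be replaced by a polylogarithmic factor, with a fixed polynomial running time?

## Appendix A: Proof of Lemma 1

Let $\xi_C$ be independent uniform signs. By symmetrization, the expected supremum is at most
$$2\,\mathbb E\sup_{X\in\mathcal X}\Big|\sum_{C\in\mathcal R\cap\mathcal F}\xi_C\,\varphi(q_C(X))\Big| .$$
The contraction principle [LT91, Theorem 4.12] allows us to remove a $1$-Lipschitz function that vanishes at zero, at the cost of a factor $2$. So the expectation is at most $4\,\mathbb E\sup_{X\in\mathcal X}|\langle G,X\rangle|$, where $G=\sum_{C\in\mathcal R\cap\mathcal F}\xi_CQ_C$.

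Grothendieck's inequality gives
$$\sup_{X\in\mathcal X}|\langle G,X\rangle|\le2\max_{u,v\in\{\pm1\}^{n+1}}u^\top Gv.$$
Given $\mathcal R$, each $u^\top Gv$ is a sum of at most $|\mathcal R|$ independent symmetric terms bounded by $6$. The maximum of these $4^{n+1}$ subgaussian variables has expectation $O(\sqrt{|\mathcal R|n})$. By Jensen's inequality, the original expectation is $O(\sqrt{mn})=O(\delta m/\log n)$. Markov's inequality finishes the proof. $\square$

## Appendix B: Proof of Lemma 2

**Uniqueness.** Let $y$ differ from $x$ in $s\ge1$ variables. At least $\frac s3\binom{n-1}2$ triples contain one of these variables. Each such triple carries a clause satisfied by $x$ and falsified by $y$. So $y$ satisfies $\mathcal R$ with probability at most $e^{-sm/(7n)}$. Since $\sum_{s\ge1}n^se^{-sm/(7n)}=o(1)$, uniqueness follows.

**Expansion.** With high probability the following holds. For all nonempty $J'\subseteq W\subseteq[n]$ with $|W|\le\min(210|J'|,\,n/4)$, some clause of $\mathcal R$ has a true literal on $J'$ and two false literals outside $W$.

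Indeed, for $|J'|=s$ there are at least $sn^2/4$ candidate clauses, so the failure probability is at most $e^{-sm/(5n)}$. There are at most $(n+1)^{211s}$ choices of $(J',W)$, and a union bound applies.

**Correction.** Given an assignment $y$, solve the linear program
$$\min\sum_iu_i\quad\text{subject to}\quad0\le u_i\le1,\qquad\sum_{i\in T(C)}u_i\ge1\ \text{ for all }C\in\mathcal C\text{ falsified by }y .$$
Then flip every variable with $u_i>0.9$.

Let $J$ be the set of errors of $y$, with $1\le|J|\le n/100$. Since $x$ satisfies $\mathcal C$, the indicator of $J$ is feasible, and so $\sum_iu_i\le|J|$. Put
$$J'=\{i\in J:\ u_i\le0.9\},\qquad W=J\cup\{j:\ u_j\ge0.05\}.$$
Then $|W|\le21|J|\le n/4$.

If $|J'|\ge|J|/10$, the expansion property gives a clause of $\mathcal R$ that $y$ falsifies and whose variables have total weight below $0.9+0.05+0.05=1$. This is impossible, so $|J'|<|J|/10$.

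Thus $J$ carries weight more than $0.81|J|$, and its complement carries less than $0.19|J|$. Fewer than $0.22|J|$ correct variables are flipped, so fewer than $0.32|J|$ errors remain. If $y=x$, the optimum is $u=0$ and nothing changes. After $\lceil\log n\rceil$ rounds, the assignment equals $x$. $\square$
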